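\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\calclayout
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Edge universality for periodic Macdonald processes]{Fredholm determinants and edge universality for periodic Macdonald processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koshida computed moments of observables of periodic Macdonald processes as formal series. At positive winding fugacity $u$ only finitely many of these moments exist. We express the expectation of their generating function under a periodic Macdonald measure, for every $u$, as a Gaussian average of a Fredholm determinant. We then determine the edge limit of the stationary periodic Macdonald--Plancherel process for all fixed $q,t\in[0,1)$ and in all regimes of period and intensity. The longest rows converge jointly, as processes, to the Airy line ensemble, to a periodic Airy line ensemble, or to a Poisson process. The proof of the Airy limits uses a local energy estimate, derived from the Pieri rule, to show that the fermions at the edge become free.
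\end{abstract}

\maketitle

\section{Introduction}

Much of the asymptotic analysis of Macdonald processes \cite{BC,BCGS} proceeds in three steps. One computes moments of observables, sums them to a Fredholm determinant, and takes a limit. Koshida \cite{K} introduced periodic Macdonald processes, which deform the periodic Schur processes of Borodin \cite{B07}, and carried out the first step. His main result \cite[Theorem 1.3]{K} is a formal integral for the joint moments of observables $\mc E_r$. For $u>0$ its integrand is not a single determinant; it is reduced to one only at $q=t$, after a random shift \cite[Proposition 1.7]{K}. This paper carries out the other two steps for general $q$ and $t$.

Fix $q,t,u\in[0,1)$ and put $c_n=(1-t^n)/(1-q^n)$. We call a complex specialization $\rho$ \emph{admissible} if $p_n(\rho)$ decays exponentially in $n$. For admissible $\rho^\pm$, the periodic Macdonald measure is
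\begin{align*}
\PP^{\rho^+,\rho^-}_{q,t;u}(\lambda)&=\frac1{\Pi_u(\rho^+;\rho^-)}\sum_\mu u^{|\mu|}P_{\lambda/\mu}(\rho^+)Q_{\lambda/\mu}(\rho^-),\\
\Pi_u(\rho^+;\rho^-)&=\frac1{(u;u)_\infty}\exp\Big(\sum_{n>0}\frac{c_n\,p_n(\rho^+)p_n(\rho^-)}{n(1-u^n)}\Big).
\end{align*}
It is a probability measure if $\rho^\pm$ are Macdonald positive, or if they are complex conjugate. For $t>0$, the observable $\mc E_r(\lambda)$ of \cite{K} is the coefficient of $z^r$ in
\begin{equation}\label{eq:E}
\mc E(z;\lambda)=\frac1{(-tz;t)_\infty}\prod_{i\ge1}\frac{1+zq^{\lambda_i}t^{1-i}}{1+zt^{1-i}}
=\prod_{j\ge1}\prod_{i=-\infty}^{\lambda'_j}\frac{1+zq^{j}t^{1-i}}{1+zq^{j-1}t^{1-i}}.
\end{equation}
The formula for $\EE[\mc E_r]$ is given an analytic meaning in \cite[Subsect.~5.5]{K} under the condition $u<t^r$, among others. This condition is necessary. The $q$-binomial theorem, applied to each $j$ in \eqref{eq:E}, gives $|\mc E_r(\lambda)|\ge \mathrm{const}\cdot t^{-r\lambda_1'}$, while $\PP(\lambda)\ge u^{|\lambda|}/\Pi_u$ for positive specializations. Summing over single columns shows that $\EE|\mc E_r|=\infty$ when $u\ge t^r$. So the moments cannot be summed for any $u>0$. However, $0<\mc E(z;\lambda)\le1$ for $z>0$, and its expectation can be computed.

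Let $\xi_1,\xi_2,\dots$ be independent, centered, rotation invariant complex Gaussians with $\mathbf E|\xi_n|^2=nu^n/(c_n(1-u^n))$. Define random specializations $\theta^\pm$ by
\begin{equation}\label{eq:theta}
p_n(\theta^+)=\frac{p_n(\rho^+)}{1-u^n}+\xi_n,\qquad p_n(\theta^-)=\frac{p_n(\rho^-)}{1-u^n}+\bar\xi_n,
\end{equation}
and put $F(w)=\exp\sum_{n>0}(p_n(\theta^+)w^n-p_n(\theta^-)w^{-n})/n$. For $x,y\in\ZZ'=\ZZ+\frac12$, set
\[
K_\xi(x,y)=\sum_{m\in\ZZ',\,m>0}[w^{x-m}]F(w)\cdot[w^{m-y}]F(w)^{-1},\qquad g_z(y)=\frac{zt^{y+1/2}}{1+zt^{y+1/2}},
\]
where Laurent coefficients are taken on $|w|=1$.

\begin{thm}\label{thm:det}
For all $q,u\in[0,1)$, $t\in(0,1)$, $z>0$ and admissible $\rho^\pm$,
\[
\EE^{\rho^+,\rho^-}_{q,t;u}[\mc E(z;\lambda)]=\mathbf E\det(1-g_zK_\xi)_{l^2(\ZZ')}.
\]
Both expectations converge absolutely.
\end{thm}

This formula allows a comparison with the periodic Schur measure $\PP_{t,t;u}$ that is uniform in the specialization.

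\begin{thm}\label{thm:compare}
For $q,t\in[0,1)$ and $\varepsilon>0$ there is a constant $C$ such that, for every $u\in[0,1)$, every real admissible $\rho$ and every $m\in\RR$, with $M=C(1-u)^{-1/2}$,
\[
\PP^{\rho,\rho}_{t,t;u}(\lambda_1'\le m-M)-\varepsilon\le\PP^{\rho,\rho}_{q,t;u}(\lambda_1'\le m)\le\PP^{\rho,\rho}_{t,t;u}(\lambda_1'\le m+M)+\varepsilon.
\]
\end{thm}

These two theorems give access to one column at one time. Our main theorem treats any number of rows at all times. Let $(\lambda(b))_{b\in\RR}$ be the stationary $\beta$-periodic Macdonald--Plancherel process of intensity $\gamma$ from \cite[Sect.~4]{K}. Its marginals at $N$ times are $N$-step periodic Macdonald processes with $u=e^{-\beta}$. At one time the specializations are $p_n(\rho^\pm)=\gamma(1-u)\delta_{n,1}$. We allow $\beta=\infty$ (see Subsect.~\ref{ss:H}), and we put
\[
L=\frac{1-t}{1-q}\,\gamma.
\]

For $0<\alpha<\infty$, let $\mc A^\alpha=(\mc A^\alpha_1>\mc A^\alpha_2>\cdots)$ be the periodic Airy line ensemble of period $\alpha$ \cite{DSYZ}. Let $\mc A^\infty$ be the stationary Airy line ensemble \cite{PS,CH}. These are ensembles of continuous curves whose values at finitely many times in $(-\alpha/2,\alpha/2)$ form a determinantal process with kernel
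\begin{equation}\label{eq:airy}
K^\alpha(s,x;s',y)=\int_\RR e^{(s-s')r}\Big(\frac1{1+e^{-\alpha r}}-\one[s>s']\Big)\Ai(x+r)\Ai(y+r)\,dr.
\end{equation}
For $\alpha=\infty$ the fraction means $\one[r>0]$.

\begin{thm}\label{thm:main}
Fix $q,t\in[0,1)$ and $k\ge1$. The following limits hold in distribution, with respect to locally uniform convergence in $s\in\RR$.
\begin{enumerate}
\item[(i)] If $L\to\infty$ and $\beta L^{1/3}\to\alpha\in(0,\infty]$, then
\[
\Big(\frac{\lambda_i(sL^{-1/3})-2L}{L^{1/3}}\Big)_{i\le k}\longrightarrow(\mc A_i^\alpha(s))_{i\le k}.
\]
\item[(ii)] Suppose that $\beta\to0$ and $\beta L^{1/3}\to0$. Put $m_\beta=\beta^{-1}\log(I_0(2\beta L)/\beta)$, where $I_0$ is the modified Bessel function. Then $(\beta(\lambda_i(\beta s)-m_\beta))_{i\le k}$ converges to constant functions, whose values are the $k$ largest points of a Poisson process of intensity $e^{-v}dv$.
\end{enumerate}
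The same holds for the columns $\lambda_i'$, with $\gamma$ in place of $L$.
\end{thm}

Every sequence with $\gamma+\beta^{-1}\to\infty$ has a subsequence of type (i) or (ii), so no regime is left out. For the $N$-step observables of \cite[Theorem 1.3]{K}, a single determinant appears in the limit for all $q$ and $t$.

\begin{cor}\label{cor}
Let $t>0$, $\gamma\to\infty$ and $\beta\gamma^{1/3}\to\alpha\in(0,\infty]$. For distinct $s_1,\dots,s_N\in(-\alpha/2,\alpha/2)$ and $v_1,\dots,v_N\in\RR$,
\[
\EE\prod_{a=1}^N\mc E\big(t^{2\gamma+\gamma^{1/3}v_a};\lambda(s_a\gamma^{-1/3})\big)\longrightarrow\det(1-K^\alpha)_{L^2(\bigsqcup_a\{s_a\}\times(v_a,\infty))}.
\]
\end{cor}

Let us compare with earlier work. At $u=0$, Borodin \cite{B18} observed that the expectation of $\mc E$ does not depend on $q$, and used this to compare $\lambda_1'$ with its Schur analogue (see also \cite{Di}). Theorems \ref{thm:det} and \ref{thm:compare} build on his idea. At $u=q=0$, convergence of the columns of an ascending Hall--Littlewood process to the Airy line ensemble was proved in \cite{ACH}, using \cite{AH}. For $u>0$, He and Wheeler \cite{HW}, extending \cite{IMS}, found contour integrals for the law of the first row at $t=0$ and of the first column at $q=0$, after a random shift.

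The edge limits that we know of for $u>0$ all have $q=t$. Betea and Bouttier \cite{BB} proved, for the Plancherel case, the convergence of the kernel in regime (i) and the Gumbel limit of $\lambda_1(0)$ in regime (ii). Dimitrov, Sarieddine, Yang and Zhou \cite{DSYZ} constructed $\mc A^\alpha$ as the limit of another periodic Schur process, and stated the case $q=t$, $\alpha<\infty$ of (i) as an expectation. To our knowledge, for general $(q,t)$ the joint convergence in (i) is new even at $u=0$ and at a single time. We do not treat $q,t\to1$, and beyond Plancherel specializations we prove only Theorems \ref{thm:det} and \ref{thm:compare}.

To prove (i), we regard the shift-mixed process as the Gibbs state of interacting lattice fermions. St\'ephan \cite{St} argued semiclassically that such systems become free at an edge, where they are dilute. We prove this for the Macdonald interaction. The interaction is not small, and it is attractive when $t>q$, so the main task is to rule out clustering.

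In Sect.~\ref{s:prelim} we set up the Fock space description. Sect.~\ref{s:gen} contains the proofs of Theorems \ref{thm:det} and \ref{thm:compare}. In Sect.~\ref{s:energy} we prove the energy estimates. In Sect.~\ref{s:limit} we deduce Theorem \ref{thm:main}(i) and Corollary \ref{cor}, and in Sect.~\ref{s:short} we prove Theorem \ref{thm:main}(ii).

\section{Preliminaries}\label{s:prelim}

Put $\kappa=\max(q,t,1/2)$ and $0^0=1$. The letters $c,C$ denote positive constants that may depend on $q$, $t$ and other fixed data, but not on $L$ or $\beta$. We write $X[\Phi]=\langle\Phi|X|\Phi\rangle$ for a quadratic form, and $\sigma(X)=\Tr(\sigma X)$ for a density matrix $\sigma$.

\subsection{Fock spaces}
Let $\mc F$ be the completion of the ring of symmetric functions for the Macdonald scalar product. It has the orthonormal basis $|\lambda\rangle=P_\lambda/\|P_\lambda\|$. Let $D$ be the degree operator, $a_{-n}$ the multiplication by $p_n$, and $a_n=a_{-n}^*$, so that $[a_n,a_{-n}]=n/c_n$.

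Let $\Xi=\mc F\otimes l^2(\ZZ)$, with charge operator $a_0$. We identify the basis vector $(\lambda,n)$ with the configuration $x=(x_1>x_2>\cdots)$ of particles at $x_i=\lambda_i-i+n+\frac12\in\ZZ'$. Unoccupied sites are holes, and $d_i=x_i-x_{i+1}$. The fermion operators $\psi_y^*$ and $\psi_y$ create and annihilate a particle at $y$, and $n_y=\psi_y^*\psi_y$. Creating a particle at $y$ raises $D+a_0^2/2$ by $y$.

\subsection{The Pieri rule}
Let $x$ be a configuration as above, or a finite subset of $\ZZ'$ in decreasing order. For $i<j$ put $r_{ij}=q^{x_i-x_j-j+i}\,t^{j-i-1}$. The exponents count the holes and the particles between $x_j$ and $x_i$. Define
\begin{gather*}
\mathsf a(r)=\frac{1-r}{1-tr}\le1,\qquad\mathsf b(r)=\frac{1-t^2r}{1-tr}\ge1,\\
U_i^+=\prod_{j<i}\mathsf a(r_{ji})\prod_{j>i}\mathsf b(r_{ij}),\qquad U_i^-=\prod_{j<i}\mathsf b(r_{ji})\prod_{j>i}\mathsf a(r_{ij}).
\end{gather*}
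Note that $U_i^\pm(x)=0$ exactly when $x_i\pm1$ is occupied. An \emph{edge} $x\to x'$ moves one particle $x_i$ to the empty site $x_i+1$. Its amplitude is
\[
w(x,x')=\big(U_i^+(x)U_i^-(x')\big)^{1/2}.
\]
Let $T_i$ be the operator that makes this move with amplitude $w$, and $S_i$ the one that makes it with amplitude $1$. Both give zero if the move is blocked.

\begin{lem}
We have $a_{-1}=\sum_iT_i$.
\end{lem}
\begin{proof}
Let the edge $x\to x'$ correspond to adding a box to row $i$ of $\mu$, with result $\lambda$. The Pieri rules \cite[VI, (6.13) and (6.24)]{M} give
\begin{align*}
\langle p_1P_\mu,Q_\lambda\rangle&=\prod_{j<i}\mathsf a(r_{ji}(x))\,\mathsf b(r_{ji}(x')),&
\langle p_1Q_\mu,P_\lambda\rangle&=\prod_{j>i}\mathsf b(r_{ij}(x))\,\mathsf a(r_{ij}(x')).
\end{align*}
For the second formula, one telescopes the product over the boxes of row $i$ with a given leg length. The product of the two expressions is $\langle\lambda|a_{-1}|\mu\rangle^2$.
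\end{proof}

For an edge that moves a particle from $y$ to $y+1$, we can also write
\begin{equation}\label{eq:w}
w^2=\prod_{z}\mathsf a(qs_z)\mathsf b(s_z),\qquad\big|\log\big(\mathsf a(qs_z)\mathsf b(s_z)\big)\big|\le C\kappa^{|z-y|}.
\end{equation}
Here $z$ runs over the other particles, and $s_z$ has a factor $q$ for each hole and a factor $t$ for each particle strictly between $z$ and $\{y,y+1\}$. In particular $\|T_i\|\le C$, and $w=1$ if $q=t$.

\subsection{The Hamiltonian}\label{ss:H}
Put
\[
H=D-L(a_1+a_{-1}).
\]
The unitary $W=e^{L(a_{-1}-a_1)}$ satisfies $WDW^*=H+L\gamma$, and normal ordering gives
\[
Wu^DW^*=e^{L\gamma(u-1)}e^{L(1-u)a_{-1}}u^De^{L(1-u)a_1}.
\]
This is the transfer operator of \cite[Sect.~4]{K}. Hence, for bounded functions $A_a$ of $\lambda$ and times $b_1<\dots<b_N<b_1+\beta$,
\begin{equation}\label{eq:trace}
\EE\prod_aA_a(\lambda(b_a))=\frac{\Tr\big(e^{-(\beta-b_N+b_1)H}A_1e^{-(b_2-b_1)H}A_2\cdots e^{-(b_N-b_{N-1})H}A_N\big)}{\Tr e^{-\beta H}}.
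\end{equation}
For $\beta=\infty$ the process is defined by the limit of \eqref{eq:trace}, which is an expectation in the unique ground state of $H$. Expanding $e^{-bH}$ in powers of $L$ realizes the process on paths that move one box at a time. For $\beta<\infty$ a periodic path has weight $e^{-\int|\lambda(b)|db}\prod_{\rm jumps}Lw$.

The map $\omega_{q,t}$ of \cite[VI.5]{M} is an isometry onto the Fock space with parameters $(t,q)$. It sends $|\lambda\rangle$ to $|\lambda'\rangle$ and $H$ to $D-\gamma(a_1+a_{-1})$. So the statement on columns in Theorem \ref{thm:main} follows from that on rows.

We use the Gibbs variational principle in the following form. Let $\omega=e^{-\beta X}/\Tr e^{-\beta X}$ and $\sigma=\mc V\omega\mc V^*$, where $\mc V$ is an isometry into a space with Hamiltonian $\widetilde X$. Since $\sigma$ and $\omega$ have the same entropy,
\begin{equation}\label{eq:gibbs}
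\sigma(\widetilde X)\ge\omega(X)-\beta^{-1}\log\big(\Tr e^{-\beta\widetilde X}/\Tr e^{-\beta X}\big).
\end{equation}

\section{The generating function of the observables}\label{s:gen}

\subsection{Proof of Theorem \ref{thm:det}}
The next lemma is a version of Glauber's representation of a thermal state as a Gaussian mixture of coherent states \cite{G}. Note that $\theta^\pm$ are almost surely admissible.

\begin{lem}\label{lem:mix}
For every bounded function $f$ we have $\EE^{\rho^+,\rho^-}_{q,t;u}[f]=\mathbf E\,\EE^{\theta^+,\theta^-}_{q,t;0}[f]$, with absolute convergence.
\end{lem}
\begin{proof}
Let $\eta$ be the specialization whose values $\eta_n=p_n(\eta)$ are independent complex Gaussians of variance $nu^n/c_n$. Then $\mathbf E[p_\mu(\eta)p_\nu(\bar\eta)]=u^{|\mu|}\langle p_\mu,p_\nu\rangle$, so $\mathbf E[P_\mu(\eta)Q_\nu(\bar\eta)]=u^{|\mu|}\delta_{\mu\nu}$. By the branching rule,
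\begin{equation}\label{eq:branch}
\sum_\mu u^{|\mu|}P_{\lambda/\mu}(\rho^+)Q_{\lambda/\mu}(\rho^-)=\mathbf E\big[P_\lambda(\rho^+,\eta)Q_\lambda(\rho^-,\bar\eta)\big].
\end{equation}
Fix $n$ and write $p^\pm=p_n(\rho^\pm)$, $\theta_n^\pm=p_n(\theta^\pm)$. For every polynomial $R$,
\[
\mathbf E\big[R(\theta_n^+,\theta_n^-)e^{-c_n\theta_n^+\theta_n^-/n}\big]=(1-u^n)\exp\Big(-\frac{c_np^+p^-}{n(1-u^n)}\Big)\mathbf E\big[R(p^++\eta_n,p^-+\bar\eta_n)\big].
\]
When $p^-=\overline{p^+}$ this follows by completing the square, and both sides are entire in $(p^+,p^-)$. Now take the product over $n$. Dominated convergence applies, because $-\re(\theta_n^+\theta_n^-)\le|\theta_n^+-\overline{\theta_n^-}|^2$, and this bound is deterministic and summable. With \eqref{eq:branch} we obtain $\mathbf E\,\PP^{\theta^+,\theta^-}_{q,t;0}(\lambda)=\PP^{\rho^+,\rho^-}_{q,t;u}(\lambda)$. Finally, the Cauchy--Schwarz inequality and the Cauchy identity give the deterministic bound
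\[
\sum_\lambda\big|\PP^{\theta^+,\theta^-}_{q,t;0}(\lambda)\big|\le\exp\sum_{n>0}\frac{c_n}{2n}\big|\theta_n^+-\overline{\theta_n^-}\big|^2.
\]
So we may sum over $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
As a formal series in the $p_n(\theta^\pm)$, the expectation $\EE^{\theta^+,\theta^-}_{q,t;0}[\mc E_r]$ does not depend on $q$. This is visible in \cite[Corollary 1.4]{K} at $u=0$; see also \cite{B18}. Each coefficient of the formal series $\EE^{\theta^+,\theta^-}_{q,t;0}[\mc E(z;\lambda)]$ is a finite combination of functions $\mc E(z;\lambda)$, which are analytic near $[0,\infty)$. Hence it does not depend on $q$ for any $z>0$.

For admissible $\theta^\pm$, replace $p_n(\theta^+)$ by $s^np_n(\theta^+)$. The expectation becomes holomorphic in $s$ near the closed unit disc, so it is the sum of its formal series, and we may put $q=t$. In that case $\mc E(z;\lambda)=\prod_y(1-g_z(y))$, where $y$ runs over the holes of $(\lambda,0)$. By Lemma \ref{lem:mix},
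\begin{equation}\label{eq:match}
\EE^{\rho^+,\rho^-}_{q,t;u}[\mc E(z;\lambda)]=\mathbf E\,\EE^{\theta^+,\theta^-}_{t,t;0}\prod_{y\text{ hole}}(1-g_z(y)).
\end{equation}
By \cite{O}, the particles of this Schur measure are determinantal with kernel $1-K_\xi$, so the holes have kernel $K_\xi$. Expanding the product gives the Fredholm series. The expansion is legitimate because $\prod_{y\text{ hole}}(1+g_z(y))\le C2^{\sqrt{|\lambda|}}$, while the measure has exponential tails in $|\lambda|$. The operator $g_zK_\xi$ is trace class because the $l^2$-norms of its rows are summable.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compare}}
We may assume $t>0$. Indeed, the constants below are uniform for $q,t\le\kappa$, and the probability measures are continuous in $t$. As in \cite{B18}, there are $\varepsilon_M\to0$ such that
\begin{equation}\label{eq:sandwich}
\one[\lambda_1'\le m-M]-\varepsilon_M\le\mc E(t^{m-1};\lambda)\le\one[\lambda_1'\le m+M]+\varepsilon_M.
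\end{equation}
For the upper bound, each factor in the last product in \eqref{eq:E} with $j=1$ and $i\ge m$ is at most $(1+q)/2$. For the lower bound, $\mc E(t^{m-1};\lambda)\ge\prod_{i\le\lambda_1'}(1+t^{m-i})^{-1}$.

We now work in the Fock space with $q=t$. Let $\Omega(\xi)$ be the unit vector proportional to $\sum_\lambda s_\lambda(\theta^+)|\lambda\rangle$, and let $\pi_m$ be the projection onto $\lambda_1'\le m$. By \eqref{eq:match} and \eqref{eq:sandwich}, the function $m\mapsto\PP^{\rho,\rho}_{q,t;u}(\lambda_1'\le m)$ agrees with $\mathbf E\|\pi_m\Omega(\xi)\|^2$, up to a bounded shift of $m$ and an error $\varepsilon/4$. By Lemma \ref{lem:mix}, $\PP^{\rho,\rho}_{t,t;u}(\lambda_1'\le m)=\mathbf E\|\pi_m\Omega(\xi^0)\|^2$, where $\xi_n^0$ has variance $nu^n/(1-u^n)\le(1-u)^{-1}$.

The laws of $\xi_n$ and $\xi_n^0$ are within $C|c_n-1|\le C\kappa^n$ in total variation. So there are $n_0=n_0(\varepsilon)$ and a coupling such that, with probability at least $1-\varepsilon/4$, the differences $\delta_n=\xi_n-\xi_n^0$ vanish for $n>n_0$ and $\sum|\delta_n|\le C(1-u)^{-1/2}$. On this event $\Omega(\xi)$ equals $W_\delta\Omega(\xi^0)$ up to a phase, where
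\[
W_\delta=\exp\sum_{n\le n_0}(\delta_na_{-n}-\bar\delta_na_n)/n.
\]
By the boson--fermion correspondence, $W_\delta^{\mp1}\psi_x^*W_\delta^{\pm1}=\sum_y\nu_{y-x}\psi_y^*$. Here $\nu_d$ are the Laurent coefficients of $\exp(\mp\sum(\delta_nw^n-\bar\delta_nw^{-n})/n)$, and Cauchy's estimate gives $|\nu_d|\le2^{-|d|}e^{C\sum|\delta_n|}$.

For an integer $m$, we have $\lambda_1'\le m$ exactly when all sites $y<-m$ are occupied. Hence a unit vector $\Phi$ in the range of $\pi_m$ satisfies
\[
\|(1-\pi_{m+M})W_\delta^{\pm1}\Phi\|^2\le\sum_{x<-m-M}\|\psi_x^*W_\delta^{\pm1}\Phi\|^2\le\sum_{x<-m-M}\ \sum_{y>-m}|\nu_{y-x}|^2.
\]
This is at most $(\varepsilon/8)^2$ once $M\ge C(1-u)^{-1/2}$. It follows that $\|\pi_m\Omega(\xi)\|\le\|\pi_{m+M}\Omega(\xi^0)\|+\varepsilon/8$, and the same holds with $\xi$ and $\xi^0$ exchanged. Squaring and averaging proves the theorem.\qed

\section{Energy estimates at the edge}\label{s:energy}

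\subsection{Stability}
On $k$-particle configurations, define the interacting and the free kinetic energy
\[
E_k=\sum_{i\le k}(2-T_i-T_i^*),\qquad E_k^0=\sum_{i\le k}(2-S_i-S_i^*).
\]

\begin{lem}\label{lem:stab}
There is $c_*>0$, independent of $k$, such that $E_k\ge2c_*E_k^0$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:rates}
\sum_{i\le k}U_i^\pm\le k-(1-t)^2\sum_{i<k}r_{i,i+1}.
\end{equation}
By reflection and continuity it suffices to treat $U^+$ and $q,t>0$. Applying the first Macdonald operator to the constant function gives
\[
\sum_{i\le k}\prod_{j\ne i}\frac{ty_i-y_j}{y_i-y_j}=\sum_{i\le k}t^{i-1}.
\]
At $y_i=q^{x_i+i}t^{-i}$ this reads $\sum_{i\le k}t^{i-1}(U_i^+-1)=0$. Now add a $(k+1)$-th particle on the left. Each $U_i^+$ with $i\le k$ increases by some $\Delta_i\ge0$, and the identity gives $\sum_{i\le k}t^{i-1}\Delta_i=t^k(1-U_{k+1}^+)$. Therefore $\sum_i\Delta_i\le t(1-U^+_{k+1})$, and $\sum_iU_i^+$ increases by at most $1-(1-t)(1-U_{k+1}^+)$. Since $U_{k+1}^+\le\mathsf a(r_{k,k+1})\le1-(1-t)r_{k,k+1}$, induction gives \eqref{eq:rates}.

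For an edge $x\to x'$ of particle $i$, put $\delta=|U_i^+(x)^{1/2}\Phi(x)-U_i^-(x')^{1/2}\Phi(x')|$. Expanding the squares and using \eqref{eq:rates},
\begin{equation}\label{eq:sos}
E_k[\Phi]=\sum_{\rm edges}\delta^2+\Big(2k-\sum_i(U_i^++U_i^-)\Big)[\Phi]\ge\sum_{\rm edges}\delta^2+2(1-t)^2\sum_{i<k}r_{i,i+1}[\Phi].
\end{equation}
On an edge, all arguments of $\mathsf a$ in $U_i^+(x)$ and $U_i^-(x')$ are at most $q$. Also $r_{ij}\le t^{j-i-1}\min(r_{i,i+1},r_{j-1,j})$. Hence
\[
|\log U_i^+(x)|+|\log U_i^-(x')|\le C\big(r_{i-1,i}(x')+r_{i,i+1}(x)\big),
\]
with $r_{0,1}=r_{k,k+1}=0$. In particular $|\Phi(x)|\le C(\delta+|\Phi(x')|)$, and so
\[
|\Phi(x')-\Phi(x)|\le C\big(\delta+r_{i-1,i}(x')|\Phi(x')|+r_{i,i+1}(x)|\Phi(x)|\big).
\]
Finally,
\[
E_k^0[\Phi]=\sum_{\rm edges}|\Phi(x')-\Phi(x)|^2+2\sum_{i<k}\one[d_i=1][\Phi],
\]
and $\one[d_i=1]\le r_{i,i+1}\le1$. So \eqref{eq:sos} gives $E_k^0\le CE_k$.
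\end{proof}

\subsection{The local energy}
From here to the end of Sect.~\ref{s:limit}, we assume that $\ell=L^{1/3}$ is large and that $\beta\ell\ge\alpha_0$ for a fixed $\alpha_0>0$. On $\Xi$ put
\[
\mc H=\ell^{-1}(H+a_0^2/2),\qquad\omega=e^{-\beta\ell\mc H}/\Tr e^{-\beta\ell\mc H}.
\]
For $\beta=\infty$, $\omega$ is the projection onto the ground state. This state describes the shift-mixed process: the charge is constant in time, independent of $\lambda$, and has weights $e^{-\beta n^2/2}$.

Let $v(y)=(y-2L)/\ell$, $\phi(y)=(1+e^{-v(y)})^{-1}$ and $\nabla_y=\psi_{y+1}-\psi_y$. We measure the energy near the edge by
\[
\mc R=\ell^2\mc K+\sum_y\phi(y)(1+|v(y)|)\,n_y,\qquad\mc K=\sum_y\phi(y)\nabla_y^*\nabla_y.
\]

\begin{prop}\label{prop:energy}
If $\sigma=U\omega U^*$ with $U$ unitary, then
\[
\sigma(\mc R)\le C\big(1+\sigma(\mc H)-\omega(\mc H)\big).
\]
\end{prop}
\begin{proof}
The idea is that removing the particles near the edge cannot lower the free energy. For $k\ge0$ put $\chi_k(x)=(\phi(x_k)-\phi(x_{k+1}))^{1/2}$, with $\phi(x_0)=1$. Then
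\[
\sum_{k\ge0}\chi_k^2=1,\qquad\sum_{k\ge i}\chi_k^2=\phi(x_i).
\]
Let $\iota_k|x\rangle=|x_1,\dots,x_k\rangle\otimes|x_{k+1},x_{k+2},\dots\rangle$. Then $\mc V\Phi=\bigoplus_k\iota_k\chi_k\Phi$ is an isometry from $\Xi$ to $(\bigwedge l^2(\ZZ'))\otimes\Xi$. On this space let $\widetilde{\mc H}$ be the sum of $\mc H$, acting on the second factor, and of the second quantization of $\mathsf k=-c_*\ell^2\Delta+|v|/2$, acting on the first. Here $\Delta$ is the lattice Laplacian. We claim that
\begin{equation}\label{eq:claim}
\mc H[\Phi]\ge\widetilde{\mc H}[\mc V\Phi]+c\,\mc R[\Phi]-C\|\Phi\|^2.
\end{equation}
By lower semicontinuity it suffices to prove this for finitely supported $\Phi$. We use the multiplication operators
\[
\mc Y=\sum_i\phi(x_i)(1+\ell/d_i),\qquad\mc Q=\sum_i\phi(x_i)/d_i^2.
\]

\emph{Step 1: localization.} Let an edge $x\to x'$ move particle $i$ from $y$ to $y+1$, and put $\delta=\phi(y+1)-\phi(y)\le C\phi(y)/\ell$. Only $\chi_{i-1}^2$ and $\chi_i^2$ change, each by $\delta$. The increments of $\phi$ within distance $\ell$ of $y$ are at least $c\delta$. Hence $\chi_i(x')^2\ge c\delta\min(d_i,\ell)$ and $\chi_{i-1}(x)^2\ge c\delta\min(d_{i-1},\ell)$, where $d_0=\infty$. It follows that
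\[
\ell^2\sum_k(\chi_k(x')-\chi_k(x))^2\le C\phi(x_i)(1+\ell/d_i+\ell/d_{i-1}).
\]
The right side has comparable values at $x$ and at $x'$. As $\phi(x_i)\le\phi(x_{i-1})$, we obtain
\begin{equation}\label{eq:ims}
\ell^2\sum_{\rm edges}\big(|\Phi(x)|^2+|\Phi(x')|^2\big)\sum_k(\chi_k(x')-\chi_k(x))^2\le C\mc Y[\Phi].
\end{equation}
The localization formula (the lattice version of \cite[Theorem 3.2]{CFKS}) is
\begin{equation}\label{eq:loc}
\sum_k\mc H[\chi_k\Phi]-\mc H[\Phi]=\ell^2\sum_{\rm edges}w\,\re\big(\overline{\Phi(x)}\Phi(x')\big)\sum_k(\chi_k(x')-\chi_k(x))^2.
\end{equation}
By \eqref{eq:ims}, this is at most $C\mc Y[\Phi]$.

\emph{Step 2: cutting.} Compress the operator
\[
\Big(\ell^2E_k+\sum_{i\le k}v(x_i)\Big)\otimes1+1\otimes\mc H
\]
by $\iota_k$. Since $x_i/\ell=2\ell^2+v(x_i)$, the result has the same diagonal as $\mc H$. Its amplitudes are those of $\mc H$, except that the factors in \eqref{eq:w} from particles across the cut are missing. For $k\ge1$ this changes $T_i$ by at most $C\kappa^{d_k+|i-k|}$ on each edge. So the two forms differ by at most $C\ell^2\kappa^{d_k}$. Moreover $\chi_k^2\le\phi(x_k)d_k/\ell$, which gives $\ell^2\sum_{k\ge1}\chi_k^2\kappa^{d_k}\le C\mc Y$. Combining this with Step 1 and Lemma \ref{lem:stab},
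\begin{equation}\label{eq:cut}
\mc H[\Phi]\ge\widetilde{\mc H}[\mc V\Phi]+c_*\ell^2\mc S+\Big(\sum_i\phi(x_i)\big(v(x_i)-\tfrac12|v(x_i)|\big)-C\mc Y\Big)[\Phi],
\end{equation}
where $\mc S=\sum_k\sum_{i\le k}(2-S_i-S_i^*)[\chi_k\Phi]$.

\emph{Step 3: the kinetic term.} The operator $2-S_i-S_i^*$ is the Dirichlet Laplacian in the variable $x_i\in(x_{i+1},x_{i-1})$. By the discrete Hardy inequality it is at least $1/(4d_i^2)$. Hence $\mc Q[\Phi]\le4\mc S$. For an edge of particle $i$ we have
\begin{align*}
\phi(x_i)|\Phi(x')-\Phi(x)|^2\le{}&2\sum_{k\ge i}|(\chi_k\Phi)(x')-(\chi_k\Phi)(x)|^2\\
&+2|\Phi(x')|^2(\chi_i(x')-\chi_i(x))^2.
\end{align*}
The form $\mc K[\Phi]$ is the sum of the left side over all edges, plus the contribution of adjacent occupied sites, which is at most $2\mc Q[\Phi]$. By \eqref{eq:ims}, $\ell^2\mc K[\Phi]\le10\ell^2\mc S+C\mc Y[\Phi]$. Therefore
\[
c_*\ell^2\mc S\ge\big(\tfrac{c_*}{20}\ell^2\mc K+\tfrac{c_*}8\ell^2\mc Q-C\mc Y\big)[\Phi].
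\]

\emph{Step 4: the remainder.} Insert this in \eqref{eq:cut}, set aside $\frac14\sum_i\phi(x_i)(1+|v(x_i)|)$, and absorb the terms $\ell/d_i$ in the squares. Then \eqref{eq:claim} follows if, for any given $c,C>0$, the sum
\[
\sum_i\phi(x_i)\big(c(\ell/d_i)^2-C+v(x_i)-\tfrac34|v(x_i)|\big)
\]
is bounded below uniformly in $x$ and $\ell$. Consider a negative term with $v(x_i)\in[m,m+1)$, $m\in\ZZ$. It has $m\le4C$ and $d_i\ge c'\ell(1+|m|)^{-1/2}$. So for each $m$ there are at most $C'(1+|m|)^{1/2}$ such terms, and each is at least $-C'(1+|m|)e^m$. The sum over $m\le4C$ converges. This proves \eqref{eq:claim}.

\emph{Step 5: the free energy.} By the Golden--Thompson inequality,
\[
\Tr e^{-\beta\ell\mathsf k}\le\Tr e^{-\alpha_0\mathsf k}\le\sum_ye^{-\alpha_0|v(y)|/2}\,e^{\alpha_0c_*\ell^2\Delta}(y,y)\le C.
\]
Hence $\Tr e^{-\beta\ell\widetilde{\mc H}}/\Tr e^{-\beta\ell\mc H}=\det(1+e^{-\beta\ell\mathsf k})\le C$. By \eqref{eq:gibbs}, $(\mc V\sigma\mc V^*)(\widetilde{\mc H})\ge\omega(\mc H)-C$. For $\beta=\infty$ this holds because $\mathsf k\ge0$. Averaging \eqref{eq:claim} in $\sigma$ finishes the proof.
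\end{proof}

\subsection{The interaction}
For $f\in L^2(\RR)$ put
\[
f^\ell(y)=\ell^{1/2}\int_{v(y)}^{v(y+1)}f,\qquad\psi^*(f)=\sum_yf^\ell(y)\psi_y^*,\qquad\psi(f)=\psi^*(f)^*.
\]
Then $\|\psi(f)\|\le\|f\|$ and $\{\psi(f),\psi^*(g)\}\to\langle f,g\rangle$ as $\ell\to\infty$.

Let $h=-\partial_v^2+v$ be the Airy operator, which has no eigenvalues. Let $\mc D$ be the span of the functions $v^je^{-av^2+bv}$ with $\re a>0$. Up to a phase, $e^{ish}$ is a product of $e^{isv}$, a translation and $e^{-is\partial_v^2}$ \cite{AvH}. So it preserves $\mc D$, and the estimates below for $f\in\mc D$ hold for $e^{ish}f$ locally uniformly in $s$.

For a lattice interval $I$, let $N_I=\sum_{y\in I}n_y$ and $\mc K_I=\sum_{y,y+1\in I}\nabla_y^*\nabla_y$. Let $\psi_I^*=|I|^{-1/2}\sum_{y\in I}\psi_y^*$ create the constant mode. The operator $N_I'=N_I-\psi_I^*\psi_I$ counts the particles in the other modes of $I$. The spectral gap of the Neumann Laplacian gives
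\begin{equation}\label{eq:gap}
N_I'\le|I|^2\mc K_I.
\end{equation}

\begin{lem}\label{lem:comm}
For $f\in\mc D$ we have $[\mc H,\psi^*(f)]=\psi^*(hf)+\mc J(f)+o(1)$, with the error in operator norm. The operator $\mc J(f)$ is bounded for each $\ell$, and
\[
|\langle\Phi|\mc J(f)|\Psi\rangle|\le C\ell^{-1/2}\,\mc R[\Phi]^{1/2}\mc R[\Psi]^{1/2}.
\]
\end{lem}
\begin{proof}
If all amplitudes were $1$, the commutator would create the lattice function $(-\ell^2\Delta+v)f^\ell$. This differs from $(hf)^\ell$ by $o(1)$ in $l^2$.

Let $w_{y,r}$ be the amplitude \eqref{eq:w} with $z$ restricted to $I=[y-r,y+r+1]$, so that $w_{y,0}=1$. The rest of $\mc H$ is $\ell^2\sum_y\sum_{r\ge1}V_I$, where
\[
V_I=(w_{y,r-1}-w_{y,r})(\psi_{y+1}^*\psi_y+\psi_y^*\psi_{y+1}).
\]
The operator $V_I$ is even, involves only sites of $I$, preserves $N_I$, and vanishes on $N_I\le1$. Its norm is at most $C\kappa^r$. Hence $\mc J(f)=\ell^2\sum_{y,r}[V_I,\psi^*(f)]$ converges in norm, and each term involves only the restriction of $f^\ell$ to $I$.

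Write this restriction as the constant $f^\ell(y)$ plus a remainder. Let $P$ be the projection onto $N_I'\ge1$. Since $\one[N_I\ge2]\le P$, we have $V_I=PV_IP$. Also $\psi_I^*$ commutes with $P$. Thus the commutator with the constant part has $P$ on both sides. The commutator with the remainder has $P$ on the left and $\one[N_I\ge1]$ on the right. Now use \eqref{eq:gap} together with
\[
|f^\ell(y)|+\ell|f^\ell(y+1)-f^\ell(y)|\le C\ell^{-1/2}\phi(y),\qquad\phi(y+d)\le e^{|d|/\ell}\phi(y).
\]
We find that $\ell^2|\langle\Phi|[V_I,\psi^*(f)]|\Psi\rangle|$ is at most
\[
C\ell^{-1/2}r^4\kappa^re^{Cr/\ell}\,\phi(y)\,(\ell^2\mc K_I)[\Phi]^{1/2}\,(\ell^2\mc K_I+N_I)[\Psi]^{1/2}.
\]
Since $\sum_y\phi(y)(\ell^2\mc K_I+N_I)\le Cre^{Cr/\ell}\mc R$, we can sum over $y$ by the Cauchy--Schwarz inequality. The sum over $r$ then converges uniformly for large $\ell$.
\end{proof}

\section{The shift-mixed process and its edge limit}\label{s:limit}

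All limits in this section are along a sequence with $\ell\to\infty$ and $\beta\ell\to\alpha\in(0,\infty]$. Put $\tau_s(X)=e^{is\mc H}Xe^{-is\mc H}$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm.

A \emph{polynomial} $B$ is a fixed noncommutative polynomial in operators $\psi(f)$ and $\psi^*(f)$, $f\in L^2(\RR)$. We write $B_s$ for the polynomial with each $f$ replaced by $e^{ish}f$. A bounded sequence of operators $X$ is \emph{null} if $\|XB\omega^{1/2}\|_2\to0$ for every polynomial $B$. A sequence of states $\sigma=U\omega U^*$, with $U$ unitary, is \emph{tame} if $\sigma(\mc H)-\omega(\mc H)$ is bounded. By Proposition \ref{prop:energy}, $\mc R$ then has uniformly bounded expectation in $\sigma$ and in all its time evolutions.

\subsection{Free fermions in the limit}

\begin{lem}\label{lem:dyn}
For every polynomial $B$ and $s\in\RR$, the sequence $\tau_s(B)-B_s$ is null.
\end{lem}
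\begin{proof}
For nonzero $f\in\mc D$ put $\Theta(f)=\psi(f)+\psi^*(f)$. It is self-adjoint and $\Theta(f)^2=\|f^\ell\|^2$, so it is a multiple of a unitary. Let $\sigma$ be tame and $\sigma'=\Theta(f)\sigma\Theta(f)/\|f^\ell\|^2$. By Lemma \ref{lem:comm}, $\sigma'$ has finite energy, and
\[
\sigma'(\mc H)-\sigma(\mc H)=\frac{\sigma(\Theta(f)[\mc H,\Theta(f)])}{\|f^\ell\|^2}\le C+C\ell^{-1/2}\sigma(\mc R)^{1/2}\sigma'(\mc R)^{1/2}.
\]
Together with Proposition \ref{prop:energy}, this shows that $\sigma'$ is tame. Every polynomial is approximated in norm, uniformly in $\ell$, by linear combinations of products of such $\Theta(f)$. Hence $X$ is null as soon as $\|X\sigma^{1/2}\|_2\to0$ for all tame $\sigma$.

Let $\sigma$ be tame and $M_r=\tau_r(\Theta(e^{i(s-r)h}f))$. By Lemma \ref{lem:comm},
\[
\frac{d}{dr}M_r=\tau_r\big(i\mc J(e^{i(s-r)h}f)-i\mc J(e^{i(s-r)h}f)^*\big)+o(1).
\]
Apply the bound on $\mc J$ to the time evolutions of $\sigma$ and of $M_0\sigma M_0$. It shows that $\frac d{dr}\sigma(M_0M_r)\to0$, uniformly for $r$ between $0$ and $s$. Thus $\sigma(M_0M_s)$, $M_0^2$ and $M_s^2$ all tend to $\|f\|^2$, and so $\|(M_s-M_0)\sigma^{1/2}\|_2\to0$. This is the assertion for $B=\Theta(f)$. The general case follows by replacing the factors of a product one at a time from the right, and by norm approximation.
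\end{proof}

The next proof is an approximate form of the standard argument that a KMS state of free fermions is quasi-free \cite[Sect.~5.2.4]{BR}.

\begin{lem}\label{lem:stat}
For every polynomial $B$, $\omega(B)$ has a limit that does not depend on $(q,t)$.
\end{lem}
\begin{proof}
Let $X=\psi^*(f)$. For $g\in C_c^\infty(\RR\setminus\{0\})$ write $g(E)=\int\hat g(s)e^{isE}ds$ and $X_g=\int\hat g(s)\tau_s(X)ds$. By Lemma \ref{lem:dyn} and dominated convergence, $X_g-\psi^*(g(h)f)$ and its adjoint are null.

Put $\mathsf n_\alpha(E)=(1+e^{\alpha E})^{-1}$ and $\mathsf n_\infty(E)=\one[E<0]$. Take an eigenbasis of $\mc H$, with eigenvalues $E_a$ and Gibbs weights $\omega_a$. Then $(X_g)_{ab}=g(E_a-E_b)X_{ab}$, and $\omega_a=(\omega_a+\omega_b)\,\mathsf n_{\beta\ell}(E_a-E_b)$ whenever $E_a\ne E_b$. Therefore
\[
\omega(X_gB)=\omega(\{X_{g\mathsf n_{\beta\ell}},B\}).
\]
We have $g\mathsf n_{\beta\ell}\to g\mathsf n_\alpha$ in $C_c^\infty$. Moreover $g(h)f\to f$ as $g$ increases to $1$, since $0$ is not an eigenvalue of $h$. It follows that
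\begin{equation}\label{eq:wick}
\omega(\psi^*(f)B)=\omega(\{\psi^*(\mathsf n_\alpha(h)f),B\})+o(1).
\end{equation}

We use induction on the length of a monomial. If it has unequal numbers of $\psi$ and $\psi^*$, its expectation vanishes by charge conservation. Any other nonconstant monomial equals $\pm\psi^*(f)B$ with $B$ odd, up to shorter monomials. The anticommutator in \eqref{eq:wick} is again a combination of shorter monomials. All coefficients that occur converge to scalar products in $L^2(\RR)$, which do not involve $q$ or $t$.
\end{proof}

\begin{lem}\label{lem:approx}
Let $\vartheta$ be a real step function with finitely many jumps that vanishes near $-\infty$, and let $A=\exp(i\sum_y\vartheta(v(y))n_y)$. There are polynomials $A^\varepsilon$, not depending on $(q,t)$, such that for every polynomial $B$,
\[
\lim_{\varepsilon\to0}\limsup_{\ell\to\infty}\|(A-A^\varepsilon)B\omega^{1/2}\|_2=0.
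\]
\end{lem}
\begin{proof}
Suppose that $\vartheta$ vanishes to the left of $v_0$. Divide $[v_0,1/\varepsilon)$ into finitely many intervals of length at most $\varepsilon$ on which $\vartheta$ is constant. Let $I$ run over the corresponding lattice intervals, with values $\vartheta_I$. The unitary
\[
A'=\prod_I\big(1+(e^{i\vartheta_I}-1)\psi_I^*\psi_I\big)
\]
differs by $o(1)$ in norm from a polynomial $A^\varepsilon$. It agrees with $A$ on the kernel of $N'=\sum_IN_I'+\sum_{v(y)\ge1/\varepsilon}n_y$. The spectrum of $N'$ consists of nonnegative integers, and $N'\le C\varepsilon\mc R$ by \eqref{eq:gap}. Hence $\|(A-A')\sigma^{1/2}\|_2^2\le C\varepsilon\,\sigma(\mc R)$. We pass from tame states $\sigma$ to polynomials $B$ as in the proof of Lemma \ref{lem:dyn}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
We compare the process with the one that has $q=t$ and the same $L$ and $\beta$.

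\emph{Real time.} Let $A_1,\dots,A_N$ be as in Lemma \ref{lem:approx}. For a polynomial $B$,
\[
\|\tau_s(A-A^\varepsilon)B\omega^{1/2}\|_2=\|(A-A^\varepsilon)\tau_{-s}(B)\omega^{1/2}\|_2.
\]
So, by Lemmas \ref{lem:dyn} and \ref{lem:approx}, $\tau_s(A)B\omega^{1/2}$ is approximated by $(A^\varepsilon)_sB\omega^{1/2}$ to any desired accuracy, if $\varepsilon$ is small and then $\ell$ is large. Apply this to $\omega(\tau_{s_1}(A_1)\cdots\tau_{s_N}(A_N))$ from right to left, choosing each $\varepsilon$ to work for both processes. By Lemma \ref{lem:stat}, the difference of this quantity between the two processes tends to zero.

\emph{Imaginary time.} Fix $s_1<\dots<s_N$ in $(-\alpha/2,\alpha/2)$. Choose $b_a>s_{a+1}-s_a$ with $\sum_ab_a<\alpha$. Consider
\[
\frac{\Tr\big(e^{-(\beta\ell-\sum_az_a)\mc H}A_1e^{-z_1\mc H}A_2\cdots e^{-z_{N-1}\mc H}A_N\big)}{\Tr e^{-\beta\ell\mc H}},\qquad0\le\re z_a\le b_a,
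\]
or its limit if $\beta=\infty$. For large $\ell$ this function is continuous, holomorphic in each variable in the open strip, and bounded by $1$ by H\"older's inequality for Schatten norms. Let $G_\ell$ be its difference between the two processes. We have just shown that $G_\ell\to0$ when all $z_a$ are imaginary.

In each variable, $\log|G_\ell|$ is subharmonic and at most $\log2$. It is therefore bounded by its Poisson integral over the boundary of the strip. By Fatou's lemma, applied to one variable after another, $G_\ell\to0$ at $z_a=s_{a+1}-s_a$. By \eqref{eq:trace}, this says that the joint characteristic functions of the numbers of particles in half-lines $v\ge v_j$, at the times $s_a/\ell$, differ by $o(1)$ between the two processes.

\emph{The case $q=t$.} Here we recall the argument of \cite[Sect.~6]{BB}. The operator $\mc H$ is the second quantization of $-\ell^2\Delta+v$, whose eigenfunctions are the Bessel functions $y\mapsto J_{y-m}(2L)$, with eigenvalues $m/\ell$, $m\in\ZZ'$. By Wick's theorem the particles are determinantal. Their rescaled kernel is \eqref{eq:airy} with three replacements: $\beta\ell$ for $\alpha$, $\ell J_{2L+\ell v}(2L)$ for $\Ai(v)$, and a Riemann sum of mesh $1/\ell$ for the integral. It is known that $\ell J_{2L+\ell v}(2L)\to\Ai(v)$ locally uniformly, and that $|\ell J_{2L+\ell v}(2L)|\le C\min(1,e^{-v})$; see \cite{BOO,La}. By dominated convergence the kernel tends to $K^\alpha$ locally uniformly. So the point processes converge.

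By Proposition \ref{prop:energy}, the expected number of particles with $v\ge R$ is at most $C/R$. Thus the counts in half-lines converge jointly to those of $\mc A^\alpha$, for $q=t$ and hence for all $(q,t)$. These counts determine the ordered particles. The charge is $O(\beta^{-1/2})=o(\ell)$ in probability, so $x_i-\lambda_i=o(\ell)$. This proves the convergence of the finite-dimensional distributions.

\emph{Tightness.} Let $X$ be bounded and $0\le b\le\beta$. The Trotter formula and H\"older's inequality give
\[
\big|\Tr\big(e^{-(\beta-b)H}e^{-b(H-X)}\big)\big|\big/\Tr e^{-\beta H}\le e^{b\|X+X^*\|/2},
\]
and the bound persists at $\beta=\infty$. First take $X=L(e^\theta-1)T_i+L(e^{-\theta}-1)T_i^*$, and then $X=L(T_i+T_i^*)$. By the path expansion of Subsect.~\ref{ss:H},
\[
\EE\,e^{\theta(\lambda_i(b)-\lambda_i(0))}\le e^{CLb\theta^2}\quad(|\theta|\le1),\qquad\EE\,2^{\#\{\text{jumps of $\lambda_i$ in }[0,b]\}}\le e^{CLb}.
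\]
The first bound gives $\EE(\lambda_i(b)-\lambda_i(0))^4\le C(Lb)^2$ for $b\ge1/L$. Interpolate $\lambda_i$ linearly from the grid $L^{-1}\ZZ$. By stationarity and Kolmogorov's criterion, the rescaled interpolation is tight. A compact set of values of $s$ involves $O(\ell^2)$ grid intervals. By the second bound, the interpolation error on all of them is $O(\log\ell)$ with high probability. This completes the proof.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{eq:sandwich} and Theorem \ref{thm:main}(i) for columns, the left side tends to $\PP(\mc A_1^\alpha(s_a)\le v_a\text{ for all }a)$. This gap probability is the stated Fredholm determinant.
\end{proof}

\section{Short periods}\label{s:short}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
For $q=t$, \cite[Theorem 1.2]{BB} states that, when $\beta\to0$ and $\beta^3L\to0$,
\begin{equation}\label{eq:gumbel}
\PP(\lambda_1(0)\le m_\beta+v/\beta)\to e^{-e^{-v}}.
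\end{equation}
The argument of $I_0$ there is $L(1-e^{-\beta})(2+\beta)=2\beta L+O(\beta^3L)$, which gives the same limit. By transposition and Theorem \ref{thm:compare}, \eqref{eq:gumbel} holds for all $(q,t)$, because $(1-u)^{-1/2}=o(1/\beta)$.

For a set $S$ of partitions, let $H_S$ be the compression of $H$ to $S$, and put $Z(S)=\Tr e^{-\beta H_S}/\Tr e^{-\beta H}$. By the path expansion, $Z(S)$ is the probability that $\lambda(b)\in S$ for all $b$.

Let $m=m_\beta+v/\beta$. We first show that
\begin{equation}\label{eq:max}
Z(\lambda_1\le m)\to e^{-e^{-v}}.
\end{equation}
The upper bound follows from \eqref{eq:gumbel}. For the lower bound, choose $M$ with $1+\sqrt{\beta L}\ll M\ll1/\beta$. Let $\vartheta(\lambda_1)$ increase linearly from $0$ to $\pi/2$ on $[m-M,m]$, and be constant on either side. The map $\Phi\mapsto(\Phi\cos\vartheta,\Phi\sin\vartheta)$ is an isometry into $l^2(\lambda_1\le m)\oplus l^2(\lambda_1\ge m-M)$. As in \eqref{eq:loc}, it raises the energy by at most $CL/M^2$. So \eqref{eq:gibbs} gives
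\[
Z(\lambda_1\le m)+Z(\lambda_1\ge m-M)\ge e^{-C\beta L/M^2}\to1.
\]
The second term is at most $\PP(\lambda_1(0)\ge m-M)\to1-e^{-e^{-v}}$. This proves \eqref{eq:max}.

Now take disjoint compact intervals $\mc I_1>\dots>\mc I_k>v$, and put
\[
S=\{\lambda:\ \beta(\lambda_i-m_\beta)\in\mc I_i\text{ for }i\le k,\ \lambda_{k+1}\le m\}.
\]
For small $\beta$, this set is the product of $k$ lattice intervals and of the set of partitions with first row at most $m$. On $S$ we have $d_1,\dots,d_k\ge c/\beta$. By \eqref{eq:w}, $H_S$ differs in norm by at most $CL\kappa^{c/\beta}=o(1)$ from the decoupled sum
\[
h_1+\dots+h_k+H_{\{\lambda_1\le m\}}.
\]
Here $h_i$ is the compression of $y-L(2+\Delta)$ to the $i$-th lattice interval.

By the Feynman--Kac formula, $e^{-\beta h_i}(y,y)$ is $I_0(2\beta L)$ times the expectation of $e^{-\int_0^\beta Y(b)db}$ on the event that $Y$ stays in the interval. Here $Y$ is a random walk bridge from $y$ to $y$, with jump rate $L$ in each direction. Its range is $O(\sqrt{\beta L})=o(1/\beta)$ in probability. Since $I_0(2\beta L)e^{-\beta y}=\beta e^{-\beta(y-m_\beta)}$, bounded convergence gives $\Tr e^{-\beta h_i}\to\int_{\mc I_i}e^{-x}dx$. With \eqref{eq:max},
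\[
Z(S)\to e^{-e^{-v}}\prod_{i\le k}\int_{\mc I_i}e^{-x}dx.
\]

The $k$ largest points of the Poisson process have density $e^{-x_1-\dots-x_k}e^{-e^{-x_k}}$ on $x_1>\dots>x_k$. Choose finitely many disjoint boxes $\mc I_1\times\dots\times\mc I_k$ of small diameter, and for each of them take $v$ just below $\mc I_k$. The limits of $Z(S)$ then form a Riemann sum for this density, and their total can be made arbitrarily close to $1$. On each of the corresponding disjoint events, the rescaled rows stay in one small box at all times. This proves the theorem.
\end{proof}

\end{document}
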